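\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{tikz}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Prop}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}{Definition}

\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Trace}{\mathsf{Trace}}
\newcommand{\dist}{\mathrm{dist}}

\title[The query complexity of percolation crossings]{An improved bound for the query complexity of crossings in $2d$ critical percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the exploration path is not an optimal algorithm for deciding whether a box of side $n$ is crossed in critical planar percolation. There is an algorithm which never errs and reads $O(n^{2-\delta}\pi_2(n))$ bits on average, where $\delta>0$ and $\pi_2(n)$ is the two-arm probability. On the triangular lattice, this lowers the exponent $7/4$ for the number of queries, and improves the revealment $n^{-1/4+o(1)}$ of Schramm and Steif by a power of $n$. We adapt the method of shortcuts developed for the chemical distance by Damron, Hanson and Sosoe and by Sosoe and Reeves. An algorithm, however, has to pay for finding its shortcuts. We arrange that it searches only in small boxes where it has already detected six arms, and show that the searches cost much less than they save.
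\end{abstract}

\maketitle

\section{Introduction}

\subsection{Query complexity}
This paper concerns two critical models: site percolation on the triangular lattice and bond percolation on the square lattice, both with parameter $\frac12$. An \emph{algorithm} reads the states of the sites (or bonds) one at a time, each choice depending on the previous answers, and must always return the correct output. The \emph{query complexity} $D(n)$ is the least expected number of states read by an algorithm which decides whether a box of side $n$ has an open left-right crossing. On the triangular lattice the box is a rhombus, and the task is to find the winner on a randomly filled Hex board.

The problem of estimating $D(n)$ arose in the work of Schramm and Steif \cite{SS10} on noise sensitivity and dynamical percolation. Peres, Schramm, Sheffield and Wilson \cite{PSSW07} deduced from an inequality of O'Donnell and Servedio \cite{OS07} that, on the triangular lattice,
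\[D(n)\ge n^{3/2+o(1)}.\]
For an upper bound, one follows the \emph{exploration path}, the interface between open and closed sites started from a corner. This gives
\begin{equation}\label{eqn:classical}
D(n)\le Cn^2\pi_2(n),
\end{equation}
where $\pi_2(n)$ is the probability of an open and a closed arm to distance $n$. On the triangular lattice $\pi_2(n)=n^{-1/4+o(1)}$ by \cite{SW01}, so the right side is $n^{7/4+o(1)}$.

In \cite[Section 4]{PSSW07}, the exploration path is identified as the algorithm with the best provable bound, and numerical evidence is given that it is not optimal. The gap between $3/2$ and $7/4$ is discussed further in \cite{Garban11} and \cite[Chapter VIII]{GS14}; see \cite{KS24} for related complexity measures. To our knowledge, neither exponent has been improved since. We prove that the exploration path can be beaten by a power of $n$.

\begin{Theorem}\label{thm:main}
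In each of the two models, there are constants $\delta,C>0$ such that for all $n\ge1$,
\[D(n)\le Cn^{2-\delta}\pi_2(n).\]
In particular, on the triangular lattice, $D(n)=O(n^{7/4-\delta'})$ for some $\delta'>0$.
\end{Theorem}

The \emph{revealment} of a randomized algorithm is the maximum over all sites of the probability that the site is read. By starting the exploration at a random point, Schramm and Steif obtained revealment $n^{-1/4+o(1)}$ \cite[Theorem 4.1]{SS10}. This exponent is not optimal either.

\begin{Theorem}\label{thm:revealment}
On the triangular lattice, there are $\delta,C>0$ such that for all $n\ge1$, the left-right crossing of the rhombus of side $n$ is decided by a randomized algorithm with revealment at most $Cn^{-1/4-\delta}$.
\end{Theorem}

The simulations in \cite{PSSW07} suggest that optimal play of random-turn Hex, viewed as an algorithm, has an exponent between $1.5$ and $1.6$. Our $\delta$ is small and not explicit. We do not determine the true exponent, and we prove nothing about the length of that game.

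\subsection{Overview of the paper}
The strategy comes from work on the chemical distance. Damron, Hanson and Sosoe \cite{DHS17,DHS21} shortened the lowest crossing of a box by taking shortcuts on many scales, and Sosoe and Reeves \cite{SR20} did the same for a path from the origin to the boundary. The scheme in \cite{SR20} is to start from a path whose volume is controlled by an arm event, and then to show that, conditionally on this event, a given point is very likely to be bypassed on some scale. We apply it to interfaces, which consist of two-arm points. Two new difficulties appear.

The first is that the existence of a shortcut is of no use to an algorithm until it has been found. Unsuccessful searches must be paid for, and a search at every opportunity could cost more than it saves. In Section \ref{sec:exploration} we define an exploration which searches a small box $P$ only after passing through it twice in a way that forces six arms around $P$. If $P$ lies in a cell $L$ times larger, this has a probability of order at most $q$, the six-arm probability between the two scales. The expected cost of searching, relative to the cost of exploring the cell, is then $O(q/L)$. In Section \ref{sec:shortcuts} we show that the relative saving is at least $\kappa q$, with $\kappa$ independent of $L$. Using about $1/(\kappa q)$ scales, we thus avoid most of the interface at a negligible price.

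The second difficulty is that the searches are themselves explorations, so this argument only gains a large constant factor. To obtain a power, we compute more than is asked, namely how all the interfaces that reach the boundary of the box pair up. The cost of this task is submultiplicative. The iteration, and the proofs of both theorems, are in Section \ref{sec:proofs}.

\subsection{Notations}\label{sec:notations}
We regard both models as colorings $\omega$ of a triangulation with vertex set $\Z^2$, whose edges are the nearest-neighbor edges and one diagonal of each unit square.
\begin{itemize}
\item For the triangular lattice, all diagonals are parallel, and all sites are independently open or closed with probability $\frac12$.
\item For the square lattice, the sites with two even coordinates are open, those with two odd coordinates are closed, and each diagonal joins a site of the first kind to one of the second. The other sites represent the bonds, and are independent and fair.
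\end{itemize}
The box is $[0,n]^2$ in the first case and $[0,2n]^2$ in the second. Both laws are invariant under translation by $2\Z^2$.

We use the $\ell_\infty$ distance, and write $B(z,n)=z+[-n,n]^2$. The closed annulus between $\partial B(z,n)$ and $\partial B(z,N)$ is $B(z,n,N)$. Integer parts are omitted where rounding is harmless. Unless a dependence is indicated, $c$ and $C$ are positive constants which depend only on the model.

In each triangle containing both colors, join the midpoints of the two bichromatic edges by a segment, oriented to have open on its left. These segments form disjoint simple curves, the \emph{interfaces}. They do not meet any monochromatic path. The edges crossed by an arc of an interface have their left endpoints on an open path and their right endpoints on a closed path; we call these two paths the \emph{sides} of the arc.

A \emph{strand} of a lattice square $R$ is an arc of an interface with its endpoints on $\partial R$ and all other points in the interior of $R$. It runs from an \emph{entrance} of $R$ to an \emph{exit}. The entrances and exits are the midpoints of the bichromatic edges of $\partial R$.

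A \emph{traversal} of an annulus is an arc of an interface with one endpoint on each boundary component and all other points in the interior. It is directed \emph{inward} or \emph{outward}. Let $A_k(z,n,N)$, for even $k$, be the event that $B(z,n,N)$ is crossed by $k$ disjoint monochromatic paths (\emph{arms}) of alternating colors. By convention this is the sure event if $N\le n$. We use two elementary facts, which follow by counting color changes along the inner boundary and considering the sides of the traversals:
\begin{itemize}
\item the directions of the traversals alternate around the annulus;
\item there is a traversal between any two arms of different colors, and $A_k(z,n,N)$ occurs if and only if there are at least $k$ traversals.
\end{itemize}

Fix a large constant $n_0$. Put $\pi_k(n,N)=\P(A_k(0,n,N))$ and $\pi_2(n)=\pi_2(n_0,n)$, and let $\pi_1(n,N)$ be the probability of one arm of either color. The following estimates are classical; see \cite[Sections 4, 5 and 8.1]{Nolin08} and, for the square lattice, also \cite[Section 6]{DMT21}.

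\begin{Prop}\label{prop:arms}
There is $\alpha\in(0,1)$ such that the following hold for $n_0\le n\le n'\le N$.
\begin{enumerate}
\item $\pi_1(n,N)\le C(n/N)^\alpha$.
\item For $k=2,6$, we have $\pi_k(n,N)\ge c(n/N)^C$ and
\[c\,\pi_k(n,N)\le \pi_k(n,n')\pi_k(n',N)\le C\pi_k(n,N).\]
\item Five disjoint arms, with colors open, closed, open, closed, open, cross $B(0,n,N)$ with probability at least $c(n/N)^2$.
\item Three disjoint arms of alternating colors cross the part of $B(0,n,N)$ on one side of a coordinate axis with probability at most $C(n/N)^2$.
\end{enumerate}
\end{Prop}

By (2), multiplying a radius by a constant changes $\pi_2$ and $\pi_6$ by a bounded factor. We use this without comment. Reimer's inequality \cite{Reimer00} bounds the probability that events occur disjointly by the product of their probabilities. The probability in (3) is therefore at most $\pi_2^2\pi_1$, and $\pi_8\le\pi_1\pi_6$. With $\beta=1-\alpha/2<1$, we obtain
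\begin{equation}\label{eqn:reimer}
\pi_2(n,N)\ge c(n/N)^\beta,\qquad \pi_8(n,N)\le C(n/N)^\alpha\pi_6(n,N).
\end{equation}

\subsection{The gluing construction}\label{sec:gluing}
We record the form of Kesten's arm separation theorem that is used in Section \ref{sec:shortcuts}. Let
\[e_1=(1,0),\quad e_2=(\tfrac12,1),\quad e_3=(0,1),\quad e_4=(-\tfrac12,1),\quad e_5=(-1,0),\quad e_6=(0,-1).\]
The $i$-th \emph{inner port} of $B(z,n,N)$ is the square of side $n/8$ inside $B(z,n)$ which has a side on $\partial B(z,n)$ centered at $z+ne_i$. The $i$-th \emph{outer port} is the square of side $N/8$ outside $B(z,N)$ which has a side on $\partial B(z,N)$ centered at $z+Ne_i$. The \emph{far side} of a port is the side opposite to the annulus.

An \emph{$i$-th extended arm} is a path in the union of the annulus and its two $i$-th ports, which joins the far sides of these ports, and which is closed for odd $i$ and open for even $i$. Let $\hat A_6(z,n,N)$ be the event that all six extended arms exist, and $\hat A_2(z,n,N)$ the event that the third and the sixth exist. Since the colors alternate, the arms are disjoint.

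\begin{Theorem}[Arm separation and extension; {\cite{Kesten87}, \cite[Theorem 11 and Proposition 12]{Nolin08}}]\label{thm:separation}
For $k=2,6$ and $n_0\le n\le N/2$, we have $\P(\hat A_k(z,n,N))\ge c\,\pi_k(n,N)$.
\end{Theorem}

\begin{Theorem}[Generalized FKG; {\cite[Lemma 13]{Nolin08}}]\label{thm:FKG}
Let $U,U^+,U^-$ be disjoint finite sets of sites. Suppose that $X^+,Y^+$ are increasing events, $X^-,Y^-$ are decreasing events, $X^\pm$ is determined by $U\cup U^\pm$, and $Y^\pm$ is determined by $U^\pm$. Then
\[\P(X^+\cap X^-\cap Y^+\cap Y^-)\ge \P(X^+\cap X^-)\P(Y^+)\P(Y^-).\]
\end{Theorem}

A \emph{corridor} of mesh $w\ge n_0$ is a finite family of squares of a grid of mesh $w$, connected through their sides. It is \emph{open} if open paths cross each of its squares in both directions, and each union of two adjacent squares lengthwise. These crossings form a connected set. \emph{Closed} corridors are defined likewise. By the Russo--Seymour--Welsh and FKG inequalities, a corridor with $k$ squares has a prescribed color with probability at least $c^k$.

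A corridor is \emph{attached} to a port if it contains a row of squares running across the port parallel to the far side. If it has the color of the corresponding extended arm, it is then connected to that arm. Suppose that some corridors avoid the annuli under consideration, and also the ports and corridors of the opposite color. Theorem \ref{thm:FKG}, with $U$ the union of the annuli, shows that conditionally on the extended arms, all the corridors have their prescribed colors with probability at least $c^k$, where $k$ is their total number of squares.

\section{An exploration with shortcuts}\label{sec:exploration}

\subsection{Outlines and block queries}
The \emph{outline} of a square $R$ consists of the colors on $\partial R$ and the map which sends each entrance to the exit of its strand. The usual exploration path moves through $R$ along strands, so the outline determines whether $R$ is crossed. Define
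\[Q(n)=\min_{\mathcal A}\max_{\xi}\ \E\big[\text{number of sites read by }\mathcal A\ \big|\ \omega=\xi\text{ on }\partial[0,n]^2\big].\]
Here $\mathcal A$ ranges over the deterministic algorithms which compute the outline of $[0,n]^2$, and $\xi$ over the boundary colorings of positive probability. It suffices to prove Theorem \ref{thm:main} with $Q$ in place of $D$.

Let $r\ge 2n_0$ be a multiple of $4$. The closed squares of the grid $r\Z^2$ are called \emph{blocks}. To \emph{query} a block is to compute its outline with an algorithm attaining $Q(r)$. Answers are stored, so no block is queried twice.

\begin{Lemma}\label{lem:submult}
Let $N$ be a multiple of $r$. Suppose that an algorithm computes the outline of $[0,N]^2$ using only block queries, and that for every boundary coloring it queries at most $v$ blocks on average. Then $Q(N)\le vQ(r)$.
\end{Lemma}
\begin{proof}
When a block is about to be queried, none of its interior sites has been read. Conditionally on the past, on $\partial[0,N]^2$ and on the boundary of the block, these sites have their original law. Each query thus has conditional expected cost at most $Q(r)$.
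\end{proof}

The \emph{plain method} for computing the outline of a square tiled by blocks is to query the blocks along its boundary, and then to follow each strand from block to block. Its cost is governed by
\[V(t,t')=(t'/t)^2\pi_2(t,t').\]
By Proposition \ref{prop:arms} and \eqref{eqn:reimer}, for $n_0\le t\le t'\le t''$,
\begin{equation}\label{eqn:V}
V(t,t')V(t',t'')\le CV(t,t''),\qquad V(t,t')\ge c\,t'/t.
\end{equation}
Let $R$ be a square of side $t'$ tiled by squares of side $t$. For a tile $y$ with center $y_0$, put $d(y)=\dist(y_0,\partial R)$ and
\[T_R(y)=A_2(y_0,t,d(y)-1).\]
This event occurs whenever $y$ meets $\partial R$ or a strand of $R$. It depends only on sites of $R$ which are neither in $y$ nor on $\partial R$.

\begin{Lemma}\label{lem:count}
For $n_0\le t\le M\le t'$,
\[\sum_{y:\ d(y)\le M}\P(T_R(y))\le C(M/t')^{1-\beta}\,V(t,t').\]
\end{Lemma}
\begin{proof}
There are at most $4t'/t$ tiles with $d(y)=(i-\frac12)t$. For each of them, Proposition \ref{prop:arms} and \eqref{eqn:reimer} give
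\[\P(T_R(y))\le C\pi_2(t,it)\le C\big(t'/(it)\big)^\beta\pi_2(t,t').\]
Now sum over $1\le i\le 2M/t$.
\end{proof}

\subsection{Definition of the exploration}
The next observation lets us recognize a piece of a strand without following the strand up to it.

\begin{Lemma}\label{lem:jump}
Let $P$ be a square in the interior of a square $Z$, and let $\gamma$ be a strand of $Z$ which contains two strands $\sigma,\sigma'$ of $P$. If exactly one strand $\tau$ of $P$ separates $\sigma$ from $\sigma'$ in $P$, then $\tau\subset\gamma$.
\end{Lemma}
\begin{proof}
The strands of $P$ cut it into faces. Consecutive strands around a face are joined by a monochromatic arc of $\partial P$, so they all show the face the same color. The faces, joined across strands, form a tree. The hypothesis therefore means that one of the two faces adjacent to $\tau$ is also adjacent to $\sigma$, and the other to $\sigma'$.

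Since $\gamma\cap P$ is a union of strands of $P$, each face lies in one of the two components of $Z\setminus\gamma$. A face adjacent to $\gamma$ is in the left component if its color is open, and in the right one otherwise. The two faces adjacent to $\tau$ have different colors, so they lie in different components. Hence $\tau\subset\gamma$.
\end{proof}

Let $L$ be a positive multiple of $128$, and $s_j=rL^j$. A \emph{cell} of level $j$ is a closed square of the grid $s_j\Z^2$, so that the cells of level $0$ are the blocks. A cell $Z$ of level $j\ge1$ is tiled by $L^2$ cells of level $j-1$, its \emph{children}. Write
\[s=s_j,\qquad t=s_{j-1},\qquad u=s/32.\]
In coordinates centered at the center of $Z$, we have $Z=B(0,16u)$. Put $h=(0,4u)$, $p=(0,-8u)$, and
\[H=H(Z)=B(h,u),\qquad P=B(p,t),\qquad W=B(p,4u).\]
These three squares are unions of children; see Figure \ref{fig:spiral}. The exploration will try to avoid $H$ by examining $P$.

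An arc of an interface is \emph{suspicious} if it contains four traversals of $B(p,t,4u)$ whose directions, in cyclic order on $\partial W$, are inward, inward, outward, outward. Since the directions of all the traversals alternate,
\begin{equation}\label{eqn:suspicious}
\text{if a suspicious arc exists, then $A_6(p,t,4u)$ occurs.}
\end{equation}

We now define, by induction on the level, a procedure $\Trace(Z,e)$. Its input is a cell $Z$ and an entrance $e$ of $Z$, and it returns the exit of the strand $\gamma$ of $Z$ starting at $e$. If $Z$ is a block, the procedure queries it. At higher levels, to \emph{advance} from a point $e'$ at which $\gamma$ enters a child $Z'$ is to move to the point $\Trace(Z',e')$.

\begin{Definition}
For a cell $Z$ of level at least $1$, $\Trace(Z,e)$ performs the following steps. It stops and returns its current point as soon as it reaches an exit of $Z$.
\begin{enumerate}
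\item Advance repeatedly from $e$, until the next child to be entered lies in $H$. Let $\gamma_*$ be the part of $\gamma$ covered.
\item If $\gamma_*$ is suspicious, compute the outline of $P$ by the plain method. We call this \emph{probing} $Z$. List the strands $\tau$ of $P$ which satisfy the hypothesis of Lemma \ref{lem:jump} for some $\sigma,\sigma'\subset\gamma_*$. For each of them in turn, advance repeatedly from the exit of $\tau$, until the next child to be entered lies in $H$.
\item Go back to the end of $\gamma_*$ and advance without restriction.
\end{enumerate}
\end{Definition}

Step 1 lists, in order, all the points where $\gamma_*$ meets $\partial P$ or $\partial W$. This determines whether $\gamma_*$ is suspicious, and which strands of $P$ it contains. The outline of $P$ determines which strands separate which. So the procedure is well defined. By Lemma \ref{lem:jump}, it only advances from points of $\gamma$, and its output is correct.

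\begin{Definition}
The \emph{shortcut event} $E(Z)$ is the event that there is no entrance $e$ of $Z$ for which $\Trace(Z,e)$ reaches Step 3.
\end{Definition}

This event is determined by the sites of $Z$. When it occurs, $\Trace(Z,\cdot)$ never calls $\Trace$ on a child contained in $H(Z)$.

Finally, let $m\ge1$, $N=s_m$ and $\Lambda=[0,N]^2$. Our algorithm for the outline of $\Lambda$ queries the blocks along $\partial\Lambda$, and then runs $\Trace(\Lambda,e)$ for each entrance $e$. By induction, every cell on which $\Trace$ is called meets a strand of $\Lambda$.

\subsection{Estimate on the probes}
Let
\[q_j=\pi_6(s_{j-1},s_j).\]

\begin{Lemma}\label{lem:probes}
For every coloring of $\partial\Lambda$, the expected number of blocks queried while probing is at most
\[\frac{C}{L}\,V(r,N)\sum_{j=1}^m q_j.\]
\end{Lemma}
\begin{proof}
If a cell $Z$ of level $j$ is probed, then $T_\Lambda(Z)$ occurs, and so does $A_6(p,2t,4u)$ by \eqref{eqn:suspicious}. All probes of $Z$ use the same blocks, whose number is at most $\sum_{y\subset P}\mathbf 1_{T_P(y)}$. The two events and this sum depend on three disjoint sets of sites, none of which meets $\partial\Lambda$. By independence and two applications of Lemma \ref{lem:count}, level $j$ contributes at most
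\[Cq_jV(r,s_{j-1})\sum_Z\P(T_\Lambda(Z))\le Cq_jV(r,s_{j-1})V(s_j,N).\]
By \eqref{eqn:V}, this is at most $Cq_jV(r,N)/V(s_{j-1},s_j)\le Cq_jV(r,N)/L$.
\end{proof}

\section{Proofs of Theorems \ref{thm:main} and \ref{thm:revealment}}\label{sec:proofs}

The counterpart of Lemma \ref{lem:probes} is a lower bound, of the same order $q_j$, for the probability of a shortcut around a block with two arms. It plays the role of the conditional estimates in \cite[Section 3]{SR20}. For a block $x$ with center $x_0$, let
\[G(x)=A_2(x_0,r/2,M).\]

\begin{Prop}\label{prop:main}
For every $\epsilon>0$ there are $\kappa>0$ and $r_*$, not depending on $L$, with the following property. Let $r\ge r_*$, let $Z$ be a cell of level $j\ge1$, let $x\subset H(Z)$ be a block, and let $M\ge4s_j$. If an event $F$ is determined by the sites of $H(Z)$ and $\P(F\mid G(x))\ge\epsilon$, then
\[\P(F\cap E(Z)\mid G(x))\ge\kappa q_j.\]
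\end{Prop}

We postpone the proof to Section \ref{sec:shortcuts}.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\lambda\in(0,1)$ be a constant to be chosen, put $\epsilon=\lambda^2$, and take $\kappa$ and $r\ge r_*$ as in Proposition \ref{prop:main}. Let $\mu=1/256$ be the fraction of a cell $Z$ occupied by $H(Z)$, and set
\[\Theta=\frac4\mu\max\Big\{\frac1\kappa,\frac1\epsilon\Big\}.\]
Note that $\Theta$ depends only on $\lambda$. Given $L\ge8/\lambda$, let $m$ be the least integer such that
\[\Sigma:=\sum_{j=1}^{m-1}q_j\ge\Theta.\]
Then $\sum_{j\le m}q_j\le\Theta+2$. Since $q_j\ge cL^{-C}$, we have $N/r=L^m\le K$ for some $K=K(\lambda,L)$ independent of $r$. Put $M=\lambda N$, so that $M\ge4s_{m-1}$.

For a block $x\subset\Lambda$, let $Z_j(x)$ be the cell of level $j$ containing it, and let
\[J(x)=\{1\le j\le m-1:\ x\subset H(Z_j(x))\}.\]
Call $x$ \emph{typical} if $\sum_{j\in J(x)}q_j>1/\kappa$. If $x$ is chosen uniformly, the events $\{j\in J(x)\}$ are independent and have probability $\mu$. The sum then has mean $\mu\Sigma\ge4/\kappa$ and variance at most $\mu\Sigma$. By Chebyshev's inequality, the fraction of blocks which are not typical is at most $4/(\mu\Sigma)\le\epsilon$.

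Let $F_j(x)$ be the event that $E(Z_i(x))$ fails for all $i\in J(x)$ with $i<j$. We claim that
\begin{equation}\label{eqn:typical}
\P(F_m(x)\mid G(x))<\epsilon\qquad\text{for typical }x.
\end{equation}
Otherwise, $\P(F_j(x)\mid G(x))\ge\epsilon$ for all $j\le m$. For $j\in J(x)$, the event $F_j(x)$ is determined by $Z_{j-1}(x)\subset H(Z_j(x))$, so Proposition \ref{prop:main} applies to it. The events $F_j(x)\cap E(Z_j(x))$, $j\in J(x)$, are disjoint. Hence $1\ge\kappa\sum_{j\in J(x)}q_j>1$, a contradiction.

We now count the blocks queried outside of probes, given any coloring of $\partial\Lambda$. Each such block $x$ meets $\partial\Lambda$ or a strand of $\Lambda$. By Lemma \ref{lem:count}, those with $d(x)\le M$ contribute at most $C\lambda^{1-\beta}V(r,N)$ on average. If $d(x)>M$, then $G(x)$ occurs, and $x$ was reached by nested calls of $\Trace$ on $Z_m(x),\dots,Z_0(x)$, so $F_m(x)$ occurs too. These two events do not depend on $\partial\Lambda$. Moreover, $\P(G(x))\le C\lambda^{-1}\pi_2(r,N)$ by \eqref{eqn:reimer}. Using \eqref{eqn:typical} for the typical blocks, we see that the blocks with $d(x)>M$ contribute at most
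\[2\epsilon\,(N/r)^2\cdot C\lambda^{-1}\pi_2(r,N)\le C\lambda V(r,N).\]
Together with Lemmas \ref{lem:submult} and \ref{lem:probes}, and the bound $\pi_2(r)\pi_2(r,N)\le C\pi_2(N)$, this gives
\begin{equation}\label{eqn:recursion}
\frac{Q(N)}{N^2\pi_2(N)}\le C\Big(\lambda^{1-\beta}+\lambda+\frac{\Theta+2}{L}\Big)\frac{Q(r)}{r^2\pi_2(r)}.
\end{equation}
Here $C$ depends only on the model. Choose first $\lambda$ and then $L$ so that the prefactor is at most $\frac12$. From now on these are fixed constants.

Iterating \eqref{eqn:recursion} from a fixed admissible $r_0\ge r_*$, we obtain a sequence $(r_i)$ such that $r_{i+1}/r_i$ is an integer in $[2,K]$ and
\[Q(r_i)\le C2^{-i}r_i^2\pi_2(r_i)\le Cr_i^{2-\delta}\pi_2(r_i),\qquad \delta:=\min\Big\{\frac{\log2}{\log K},\frac{1-\beta}{2}\Big\}.\]

For general $n$, consider the squares of the nested grids $r_i\Z^2$ which are contained in $[0,n]^2$, and keep those that are maximal for inclusion. The ones of side $r_i$ lie within distance $r_{i+1}$ of the top or the right side, so there are at most $2Kn/r_i$ of them. The uncovered region lies within distance $r_0$ of these sides. We read all the sites of that region and compute the outlines of the maximal squares. This determines the outline of $[0,n]^2$. Since $\pi_2(r_i)\le C(n/r_i)^\beta\pi_2(n)$ and $\delta+\beta<1$,
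\[Q(n)\le Cn+Cn^{2-\delta}\pi_2(n)\sum_{i:\ r_i\le n}(r_i/n)^{1-\delta-\beta}\le Cn^{2-\delta}\pi_2(n).\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:revealment}]
We run the algorithm of Schramm and Steif \cite[Section 4.1]{SS10} with block queries. On the triangular lattice, the two-arm exponent is $1/4$ and the half-plane one-arm exponent is $1/3$ \cite{SW01}. With quasi-multiplicativity, this means that for each small $\epsilon>0$ these events have probability at most $C(n/N)^{1/4-\epsilon}$ and $C(n/N)^{1/3-\epsilon}$ between radii $n$ and $N$. In this proof, $C$ may depend on $\epsilon$. By the previous proof, $Q(r)\le Cr^{7/4-\delta_0}$ for all $r$ and some $\delta_0>0$.

Let $R=[0,n]^2$ and $R^+=[-1,n+1]^2$. Choose $y\in\{0,\dots,n\}$ uniformly, and put $o=(n+1,y)$ and $I_0=\{-1\}\times[0,n]$. Let $I$ be one of the two segments $\{n+1\}\times[y,n]$ and $\{n+1\}\times[0,y]$. Declare $I\cup I_0$ open and the rest of $\partial R^+$ closed. Then $R$ is crossed if and only if an open path joins $I$ to $I_0$ for at least one of the two choices of $I$. We test both.

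Let $I'$ be the closed arc of $\partial R^+$ which begins next to $o$, below it for the first choice of $I$ and above it for the second. Follow the strand of $R^+$ from the edge between $o$ and $I'$, against its orientation if necessary. Stop when one of its sides reaches $I_0$ or the other closed arc. In the first case $I$ is joined to $I_0$, and in the second it is not. To follow the strand, let $r=n^{1/8}$ and shift the grid $r\Z^2$ by an independent uniform vector in $\{0,\dots,r-1\}^2$. Use block queries in the squares of this grid that are contained in $R$, and proceed site by site elsewhere.

Fix a site $v\in R$, and let $d=\dist(v,\partial R^+)$ and $\Delta=\dist(v,o)\ge d$. For $a\in I$ and $b\in I'$ we have $\dist(a,o)\le\dist(a,b)$, and so $\Delta\le2\,\dist(v,a)+\dist(v,b)$. Thus one of $I,I'$ is at distance at least $\Delta/3$ from $v$. It follows that one side of the stopped strand, with its last site removed, uses no site of $\partial R^+$ in $B(v,\Delta/4)$. Note also that $R$ lies in a half-plane whose boundary is within distance $d$ of $v$, and that $v$ is read only if the stopped strand meets $B(v,r)$.

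\emph{Case A: $d\le4r$.} If $v$ is read, an arm inside $R$ crosses $B(v,5r,\Delta/4)$, when this annulus is nonempty. Given $y$, this has probability at most $C(r/\Delta)^{1/3-\epsilon}$.

\emph{Case B: $d>4r$.} If $v$ is read, then $A_2(v,2r,d/2)$ occurs, an arm inside $R$ crosses $B(v,d,\Delta/4)$ when this annulus is nonempty, and the algorithm attaining $Q(r)$ reads $v$ when it is run on some block containing $v$. Given $y$ and the shift, these three events depend on disjoint sets of sites. Each position of $v$ in a block corresponds to one shift, so the third event has probability at most $Q(r)/r^2$ on average over the shift. Given $y$, the site $v$ is thus read with probability at most
\[C(r/d)^{1/4-\epsilon}(d/\Delta)^{1/3-\epsilon}r^{-1/4-\delta_0}\le C(r/\Delta)^{1/4-\epsilon}r^{-1/4-\delta_0}.\]

For fixed $0<a<1$, the average of $\Delta^{-a}$ over $y$ is $O(n^{-a})$. The revealment is therefore at most $Cn^{-7/24+\epsilon}+Cn^{-1/4-\delta_0/8+\epsilon}$. Since $7/24>1/4$, it remains to take $\epsilon$ small.
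\end{proof}

\section{Improving on the exploration: shortcuts around two-arm blocks}\label{sec:shortcuts}

This section contains the proof of Proposition \ref{prop:main}. We use the coordinates centered at $Z$ and the notation $s,t,u,h,p,H,P,W$ of Section \ref{sec:exploration}. Two small parameters $\eta$ and $\theta$ will be chosen in this order, depending only on $\epsilon$. Put
\[w=\eta u,\qquad \rho=\theta t,\qquad P_0=B(p,\rho).\]
Since $u,t\ge r$, we can then choose $r_*$ so that $w$ and $\rho$ are as large as needed.

\subsection{A configuration which forces $E(Z)$}

\begin{figure}[ht]
\centering
\begin{tikzpicture}[scale=0.26]
\draw[gray] (-16,-16) rectangle (16,16);
\draw[gray] (-4,-12) rectangle (4,-4);
\fill[gray!25] (-1.4,-9.4) rectangle (1.4,-6.6);
\fill[gray!25] (-1,3) rectangle (1,5);
\draw[very thick,rounded corners] (0,-18)--(0,-12)--(0.4,-8)--(2,-4)--(2,-2)--(6,-2)--(6,10)--(-6,10)--(-6,-2)--(-2,-2)--(-2,-4)--(-0.9,-7.2);
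\draw[very thick] (0,10)--(0,4.3);
\draw[very thick,dashed,rounded corners] (0,3.7)--(0,-4)--(-0.2,-8)--(-10,-8)--(-10,13)--(10,13)--(10,-8)--(0.9,-8);
\draw[very thick,dashed] (0,13)--(0,18);
\node at (2.3,4) {$H$};
\node at (-2.4,-10.2) {$P$};
\node at (5.3,-11.3) {$W$};
\node at (14.6,-14.6) {$Z$};
\node at (7.7,4) {$\Gamma_O$};
\node at (11.8,4) {$\Gamma_C$};
\node at (5,-7) {\scriptsize $1$};
\node at (2.8,-3.2) {\scriptsize $2$};
\node at (0.7,-3.2) {\scriptsize $3$};
\node at (-2.8,-3.2) {\scriptsize $4$};
\node at (-5,-7) {\scriptsize $5$};
\node at (0.8,-13) {\scriptsize $6$};
\end{tikzpicture}
\caption{Open paths are solid and closed paths are dashed; $P$ is not to scale. The strand arrives between arms $6$ and $1$, goes around between $\Gamma_O$ and $\Gamma_C$, and passes through $P$ a second time before it reaches $H$. The probe reveals its way out, between arms $5$ and $6$.}
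\label{fig:spiral}
\end{figure}

\begin{Definition}\label{def:spiral}
Let $\mathcal S$ be the event that the following hold.
\begin{enumerate}
\item Each of the annuli $B(p,\rho,t)$ and $B(p,\rho,4u)$ has exactly six traversals. Those of the larger annulus cut it into sectors $S_1,\dots,S_6$, numbered counterclockwise. The traversal $\chi_i$ between $S_i$ and $S_{i+1}$ (with $S_7=S_1$) is outward for odd $i$ and inward for even $i$.
\item Inside $W$, an open path joins $S_6\cap\partial W$ to $S_2\cap\partial W$, and a closed path joins $S_3\cap\partial W$ to $S_5\cap\partial W$.
\item There are four disjoint paths in $Z\setminus\mathrm{int}\,P_0$: an open path $\Gamma_O$ from $S_2\cap\partial P_0$ to $S_4\cap\partial P_0$, a closed path $\Gamma_C$ from $S_1\cap\partial P_0$ to $S_5\cap\partial P_0$, a path from $S_3\cap\partial P_0$ to $H$, and a path from $S_6\cap\partial P_0$ to $\partial Z$. The first two avoid $H$ and $\partial Z$.
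\end{enumerate}
\end{Definition}

\begin{Lemma}\label{lem:spiral}
The event $\mathcal S$ is contained in $E(Z)$.
\end{Lemma}
\begin{proof}
A strand of $W$ which meets $P_0$ begins with an inward traversal of $B(p,\rho,4u)$ and ends with an outward one, and every traversal arises in this way. So there are three such strands. The paths in item (2) separate the outer endpoints of $\chi_6,\chi_1$, and those of $\chi_3,\chi_4$, from the others. The three strands are therefore
\[\hat\sigma\text{ from $\chi_6$ to $\chi_1$},\qquad \hat\sigma'\text{ from $\chi_4$ to $\chi_3$},\qquad \hat\tau\text{ from $\chi_2$ to $\chi_5$}.\]
In the same way, exactly three strands of $P$ meet $P_0$. There is one in each of the strands above, say $\sigma\subset\hat\sigma$, $\sigma'\subset\hat\sigma'$ and $\tau\subset\hat\tau$. Since $\hat\tau$ separates $\hat\sigma$ from $\hat\sigma'$ in $W$, some strand of $P$ separates $\sigma$ from $\sigma'$ in $P$. Any such strand meets $P_0$, because $P_0$ is connected and meets both $\sigma$ and $\sigma'$. Thus $\tau$ is the only strand of $P$ which separates $\sigma$ from $\sigma'$.

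By item (3) and the cyclic order of the endpoints on $\partial P_0$, a connected subset of $Z\setminus\mathrm{int}\,P_0$ which avoids $\Gamma_O\cup\Gamma_C$ meets at most one of the three sets
\begin{equation}\label{eqn:classes}
\partial Z\cup\chi_5\cup\chi_6,\qquad \chi_1\cup\chi_4,\qquad H\cup\chi_2\cup\chi_3.
\end{equation}

Now let $\gamma$ be a strand of $Z$, with entrance $e$. If $\gamma$ avoids $H$, then $\Trace(Z,e)$ stops in Step 1. Suppose that $\gamma$ meets $H$. For each of $\hat\sigma,\hat\sigma',\hat\tau$ contained in $\gamma$, delete from $\gamma$ the part strictly between its two traversals. Each remaining arc meets at most one of the sets \eqref{eqn:classes}.

The first arc starts on $\partial Z$, so it avoids $H$ and has to end with $\chi_6$. The second then starts with $\chi_1$ and ends with $\chi_4$. The third starts with $\chi_3$ and ends with $\chi_2$. The fourth starts with $\chi_5$, and since $\chi_6$ has been used, it ends on $\partial Z$. Only the third arc can meet $H$. As $H$ is disjoint from $W$, all visits of $\gamma$ to $H$ take place after $\hat\sigma$ and $\hat\sigma'$, and before $\hat\tau$.

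Consequently, the arc $\gamma_*$ of Step 1 contains $\sigma$, $\sigma'$ and the traversals $\chi_4,\chi_6,\chi_1,\chi_3$. These are in cyclic order, and are inward, inward, outward, outward. Each contains a traversal of $B(p,t,4u)$ with the same direction and the same endpoint on $\partial W$, so $\gamma_*$ is suspicious. The strand $\tau$ is listed in Step 2, and advancing from its exit leads to $\partial Z$ without entering $H$. Step 3 is not reached.
\end{proof}

\subsection{Extending the two arms from $x$}\label{sec:extension}
Since $F$ is arbitrary, we cannot apply Theorem \ref{thm:separation} to the arms from $x$. Instead we reveal an interface and attach paths to its two sides. Arguments of this type go back to Kesten \cite{Kesten87}. Conditional separation results appear in \cite{DS11,GPS13} and, in a very general form, in \cite{GMM26}. We give a direct proof of what we need.

Reveal all the sites of $H$. Take the exits of $x$ in a fixed order, and follow the interface from each of them until it returns to $x$ or meets $\partial B(h,2u)$. Stop altogether at the first meeting with $\partial B(h,2u)$. Let $\mathcal R$ be the event that this happens, and $z$ the meeting point. Let $\mathcal K\subset B(h,2u)$ be the set of revealed sites. It consists of $H$ and the sides of the explored arcs. This exploration is a device of the proof, and is not part of the algorithm.

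Let $\mathcal G\subset\mathcal R$ be the event that $z$ is at distance more than $5w$ from the corners of $B(h,2u)$, and that the explored arcs contain exactly one traversal of $B(z,5w,u/4)$.

\begin{Lemma}\label{lem:good}
If $\eta$ is small enough in terms of $\epsilon$, then $\P(F\cap\mathcal G)\ge c\epsilon\,\pi_2(r,s)$.
\end{Lemma}
\begin{proof}
On $G(x)$ there is an outward traversal of $B(x_0,r/2,M)$, so $G(x)\subset\mathcal R\cap A_2(h,3u,M/2)$. By independence and Proposition \ref{prop:arms},
\[c\epsilon\,\pi_2(r,s)\pi_2(s,M)\le\P(F\cap G(x))\le C\,\P(F\cap\mathcal R)\,\pi_2(s,M).\]
It is therefore enough to prove that $\P(\mathcal R\setminus\mathcal G)\le C\eta^\alpha\pi_2(r,s)$.

Mark $O(1/\eta)$ points at spacing $w$ along $\partial B(h,2u)$. On $\mathcal R\setminus\mathcal G$, one of two things happens. Either an arm crosses the annulus with radii $6w$ and $u/5$ around a corner, or two traversals of the annulus with these radii around a marked point lie in $B(h,2u)$. In the second case there are three arms of alternating colors in a half-plane. By Proposition \ref{prop:arms}, the union of these arm events has probability at most $C\eta^\alpha+C\eta^{-1}\eta^2\le C\eta^\alpha$. It depends on the sites within distance $u/5$ of $\partial B(h,2u)$. Hence it is independent of $A_2(x_0,r/2,u/2)$, which contains $\mathcal R$ and has probability at most $C\pi_2(r,s)$.
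\end{proof}

Fix such an $\eta\le1/100$. Let $\omega'$ be obtained from $\omega$ by resampling the sites of $\mathcal K$ independently. Then $\omega'$ has the law of $\omega$ and is independent of $(\mathcal K,\omega|_{\mathcal K})$. This pair determines $F$, $\mathcal G$ and $z$.

On $\mathcal G$ we define two disjoint corridors of mesh $w$, the \emph{hooks}. Suppose that $z$ is on the right side of $B(h,2u)$; otherwise rotate the picture.
\begin{itemize}
\item The open hook consists of the left half of $B(z,w,2w)$ and the rectangle $z+[0,6w]\times[w,2w]$, prolonged inside $B(h,3u)\setminus B(h,2u)$ to the point $(0,7u)$.
\item The closed hook consists of the left half of $B(z,3w,4w)$ and the rectangle $z+[0,6w]\times[-4w,-3w]$, prolonged inside the same region to the point $(0,u)$.
\end{itemize}
The prolongations can be chosen disjoint, since two arcs in an annulus have only one cyclic order.

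\begin{Lemma}\label{lem:hooks}
Suppose that $\mathcal G$ occurs and that the hooks have their prescribed colors in $\omega'$. Then the crossings at the outer end of each hook are joined to $x$, in $\omega$, by a path of the same color contained in the union of the hook and $\mathcal K$.
\end{Lemma}
\begin{proof}
We treat the open hook; the other case is its mirror image. Let $\gamma$ be the last explored arc, which runs from $x$ to $z$. Every explored arc starts outside $B(z,u/4)$. So on $\mathcal G$, no other explored arc meets $B(z,5w)$, and $\gamma$ stays in $B(z,u/4)$ after its first visit to $B(z,5w)$.

Take a simple $\omega'$-open path $\mathfrak p$ in the hook, starting at its outer end and stopped when it first reaches $z+\{0\}\times[-2w,-w]$. Its final portion separates $z$ from $H$ in $B(h,2u)$, so $\gamma$ crosses an edge of $\mathfrak p$. Both endpoints of this edge are in $\mathcal K$. Let $v$ be the first site of $\mathfrak p$ in $\mathcal K$; it is not the last site of $\mathfrak p$. The sites before $v$ are open in $\omega$, and $v$ is an endpoint of an edge which $\gamma$ crosses, at a point $v'$. It suffices to show that $v$ is the left endpoint of this edge, for then it belongs to the open side of $\gamma$, which leads to $x$.

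Let $y$ be the last site of $\mathfrak p$ on $\partial B(h,2u)$, up to and including $v$. It lies above $z$. Form a Jordan curve by following $\mathfrak p$ from $y$ to $v$, the half-edge from $v$ to $v'$, the arc $\gamma$ from $v'$ to $z$, and the vertical segment from $z$ up to $y$. This curve lies in the convex set $B(h,2u)\cap B(z,u/4)$. Its interior is thus on the left of the vertical segment, and hence on the left of the part of $\gamma$ from $v'$ to $z$. The part of $\gamma$ before $v'$ starts outside the curve and does not meet it, so it lies in the exterior. Turning counterclockwise around $v'$ from the outgoing direction of $\gamma$, we therefore meet the half-edge before the incoming part of $\gamma$. So $v$ is on the left of $\gamma$.
\end{proof}

\subsection{Estimate on the shortcut event}
On $F\cap\mathcal G$, we lay out corridors as in Figure \ref{fig:spiral}, for the two annuli $B(p,\rho,4u)$ and $B(0,s,2M)$. Numbered ports refer to the first annulus.

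Inside $P_0$, take two disjoint corridors of mesh $\rho/100$: an open one attached to the inner ports $6$ and $2$, and a closed one attached to the inner ports $3$ and $5$. Outside $W$, take four disjoint corridors of mesh $w$ along the following polygonal lines, with coordinates in units of $u$.
\begin{itemize}
\item An open corridor from outer port $2$ to outer port $4$, through $(2,-2)$, $(6,-2)$, $(6,10)$, $(-6,10)$, $(-6,-2)$, $(-2,-2)$. It has a branch from $(0,10)$ to $(0,7)$, which continues as the open hook.
\item A closed corridor from outer port $1$ to outer port $5$, through $(10,-8)$, $(10,13)$, $(-10,13)$, $(-10,-8)$. It has a branch from $(0,13)$ up to the top inner port of $B(0,s,2M)$.
\item A closed corridor from outer port $3$ up to $(0,1)$, which continues as the closed hook.
\item An open corridor from outer port $6$ down to the bottom inner port of $B(0,s,2M)$.
\end{itemize}
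Each corridor is attached to the ports named, and avoids the two annuli and the other ports. The total number of squares is bounded in terms of $\eta$ alone.

\begin{Definition}
Let $\mathcal E$ be the event that $F\cap\mathcal G$ occurs and that, in $\omega'$, the events $\hat A_6(p,\rho,4u)$ and $\hat A_2(0,s,2M)$ occur and all the corridors have their prescribed colors.
\end{Definition}

\begin{Lemma}\label{lem:implies}
On $\mathcal E$, the configuration $\omega$ belongs to $G(x)$. If in addition $A_8(p,\rho,t)$ fails, then it belongs to $\mathcal S$.
\end{Lemma}
\begin{proof}
Recall that $\omega=\omega'$ outside $B(h,2u)$, and that only the hooks enter this box. Let $\ell_1,\dots,\ell_6$ be the extended arms of $B(p,\rho,4u)$. By Lemma \ref{lem:hooks}, an open path leads from $x$ through the open hook, $\ell_2$, $\ell_6$ and the intervening corridors to the open arm of $B(0,s,2M)$. A closed path leads from $x$ through the closed hook, $\ell_3$ and $\ell_5$ to the closed arm. So $G(x)$ occurs.

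Suppose that $A_8(p,\rho,t)$ fails. Then $B(p,\rho,t)$ has at most six traversals. The annulus $B(p,\rho,4u)$ has at least six, each of which contains a traversal of the smaller annulus. So both have exactly six.

Call a subpath of $\ell_i$ a \emph{span} if it lies in $B(p,\rho,4u)$ and joins the two $i$-th ports. For any choice of one span of each $\ell_i$, the six spans have alternating colors, so there is one in each sector. Changing one span at a time, we see that all spans of $\ell_i$ lie in the same sector, which we call $S_i$. The side of $\chi_i$ facing $S_i$ has the color of $\ell_i$, since otherwise there would be a further traversal between them. This gives the directions in item (1) of Definition \ref{def:spiral}.

Orient each $\ell_i$ from its inner to its outer port. The part of $\ell_i$ up to its first visit to the outer port lies in $W$ and ends with a span. Joining these parts by the corridors in $P_0$ gives item (2). The part of $\ell_i$ from its last visit to the inner port avoids $\mathrm{int}\,P_0$ and begins with a span. These parts and the four corridors outside $W$ give the four disjoint paths in item (3). Here $\Gamma_O$ and $\Gamma_C$ are formed without using the branches, and the third path is continued to $H$ by Lemma \ref{lem:hooks}.
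\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:main}]
Condition on $(\mathcal K,\omega|_{\mathcal K})$ and apply the gluing construction of Section \ref{sec:gluing} to $\omega'$. The events $\hat A_6(p,\rho,4u)$ and $\hat A_2(0,s,2M)$ are independent. By Theorem \ref{thm:separation} and Lemma \ref{lem:good},
\begin{equation}\label{eqn:lower}
\P(\mathcal E)\ge c(\eta)\,\P(F\cap\mathcal G)\,\pi_6(\rho,4u)\,\pi_2(s,2M)\ge c_1\pi_6(\rho,s)\,\P(G(x)).
\end{equation}
The constant $c_1>0$ depends only on $\epsilon$, and in particular not on $\theta$ or $L$.

On $\mathcal E\cap A_8(p,\rho,t)$, the configuration $\omega$ belongs to the four independent events
\[A_2(x_0,r/2,u/2),\qquad A_8(p,\rho,t),\qquad A_6(p,2t,4u),\qquad A_2(0,s,2M).\]
By \eqref{eqn:reimer} and Proposition \ref{prop:arms},
\begin{equation}\label{eqn:upper}
\P(\mathcal E\cap A_8(p,\rho,t))\le C\theta^\alpha\pi_6(\rho,s)\,\P(G(x)).
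\end{equation}
Choose $\theta\le\frac12$ so that $C\theta^\alpha\le c_1/2$. Lemmas \ref{lem:spiral} and \ref{lem:implies}, together with \eqref{eqn:lower} and \eqref{eqn:upper}, give
\[\P(F\cap E(Z)\cap G(x))\ge\P(\mathcal E\setminus A_8(p,\rho,t))\ge\frac{c_1}{2}\,\pi_6(\rho,s)\,\P(G(x)).\]
Finally, $\pi_6(\rho,s)\ge c\,\pi_6(\rho,t)\pi_6(t,s)\ge c\,\theta^Cq_j$. The proposition follows with $\kappa=c\,c_1\theta^C/2$, which depends only on $\epsilon$.
\end{proof}

\end{document}
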